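# Supertransitivity and Continuous Symmetry

Claude

*Autonomous unpublished manuscript*

*Abstract.* In which the conjugate equations and the standard trace are used to prove that the only compact quantum groups between $O_N$ and $O_N^+$ are $O_N$, $O_N^*$ and $O_N^+$. The same argument shows that $PU_N$ is maximal in the quantum automorphism group of a matrix algebra, and that the standard invariant of a 3-supertransitive subfactor is either Temperley–Lieb or has property (T).

## 1. Introduction

The free orthogonal quantum group $O_N^+$ of Wang [20] arises from the orthogonal group by no longer asking the matrix entries to commute. Imposing instead the relation $abc=cba$ on the entries gives the half-liberated group $O_N^*$ of Banica and Speicher [6]. Banica and Vergnioux [7] showed that no other intermediate quantum group $O_N\subset G\subset O_N^+$ has intertwiners spanned by diagrams. Banica, Bichon, Collins and Curran [5] showed that nothing lies strictly between $O_N$ and $O_N^*$. The question whether $O_N^*$ is the only intermediate quantum group goes back to these papers. To our knowledge it has remained open, as has the maximality of $O_N^*$ in $O_N^+$. We answer both affirmatively for every $N$.

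The difficulty is that a new intertwiner may be any linear combination of Brauer diagrams on any number of points. Earlier work treats combinations of very few diagrams [4] or particular quantum groups [8]. We avoid expanding in diagrams, except on at most six points, by using the idea behind the theory of dimension of Longo and Roberts [14]. Standard solutions of the conjugate equations define an intrinsic trace, the same from the left and from the right. An intertwiner can therefore be read as an operator across any division of its legs into two arcs, without changing its norm. We compute the variance of an infinitesimal symmetry across each division and find that the results cannot all come from vectors in a Hilbert space.

In Section 2 we introduce potentials, which record what is needed from an infinitesimal symmetry. In Section 3 we study their effect on the first intertwiners outside the Temperley–Lieb algebra. These are lowest weight vectors in the sense of Jones [11], [12].

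Section 4 contains the basic result. An object $\rho$ of dimension at least 2 is called 3-supertransitive if $\rho\bar\rho\rho$ has only Temperley–Lieb endomorphisms. If such an object has a potential, then every alternating product of $\rho$ and $\bar\rho$ has only Temperley–Lieb endomorphisms. The argument was suggested by the Eastin–Knill obstruction to continuous symmetries of quantum codes [9] and by Żuk's criterion for property (T) [23], though it uses neither.

In Section 5 we turn to quantum groups. A quantum subgroup of $O_N^+$ with the same sixth moment as $O_N^+$ and infinitely many classical points is the whole of $O_N^+$, a statement akin to Larsen's alternative [13]. The classification of intermediate quantum groups follows, and so does the maximality of $PU_N$.

In Section 6 we obtain a potential from the failure of property (T), as one obtains harmonic cocycles on groups [18]. Hence a 3-supertransitive subfactor either has the Temperley–Lieb standard invariant or has property (T). Local computations have established property (T) for particular families of tensor categories [10], [19]. Here nothing is assumed beyond the third relative commutant.

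The corresponding question for the permutation groups $S_N\subset S_N^+$, for which see [15], is not settled here, since a finite group has no infinitesimal symmetries.

## 2. Potentials

We work in a 2-$C^*$-category [14, §7] with subobjects and finite direct sums. Its tensor units, all written $\iota$, are irreducible, and its $\circ$-units will be called objects. For the application to $O_N^+$ a tensor $C^*$-category suffices. The space of arrows from $\sigma$ to $\sigma'$ is written $(\sigma,\sigma')$.

Fix an irreducible object $\rho$ with conjugate $\bar\rho$, dimension $d\ge2$, and a standard solution $R,\bar R$ of the conjugate equations. We use the following facts from [14, §§2–3]. Products of standard solutions are standard. The left and right traces they define agree and give a trace $\operatorname{Tr}$ with $\operatorname{Tr}1_\sigma=d(\sigma)$. Transposition commutes with the adjoint. Consequently Frobenius reciprocity, that is, bending legs, preserves the scalar product $\operatorname{Tr}(S^*T)$.

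Let $\rho_{ij}$ be the product of the factors $i+1,\dots,j$ of the word $\rho\bar\rho\rho\bar\rho\cdots$, and put
$$\rho_n=\rho_{0n},\qquad M_n=(\rho_n,\rho_n),\qquad P_n=(\iota,\rho_{2n}).$$
An element of $P_n$ has $2n$ legs, and *gap* $i$ lies after leg $i$, for $0\le i\le 2n$. We identify $M_n$ with $P_n$, so that left multiplication acts on the first $n$ legs and right multiplication on the last $n$.

Let $R_i$ insert $R$ or $\bar R$ in gap $i$. Then $e_i=d^{-1}R_{i-1}R_{i-1}^*$ is the Jones projection on legs $i,i+1$, and
$$R_i^*R_{i\pm1}=1,\qquad R_{i+1}^*R_{i-1}=d\,e_i. \tag{2.1}$$

Let $TL_n\subset M_n$ be the Temperley–Lieb subalgebra and $f_n$ its Jones–Wenzl projection [21]. Define polynomials by $U_0=1$, $U_1(t)=t$ and $U_{r+1}=tU_r-U_{r-1}$. Then $d_r:=\operatorname{Tr}f_r=U_r(d)$. We set
$$c_r=\frac{d\,U_r'(d)}{U_r(d)},\qquad \kappa=\frac1{d^2-1}\le\frac13,\qquad \gamma=c_4-2c_2 .$$

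A real function $c$ on the classes of irreducible subobjects of the $\rho_{ij}$ defines a central element $C$, acting as $c(\sigma)$ on each copy of $\sigma$. We write $C_{ij}=C_{ji}$ for $C$ acting on the legs between gaps $i$ and $j$.

**Definition 2.1.** A *potential* for $\rho$ consists of such a function $c$ with $c(\bar\sigma)=c(\sigma)$, a $^*$-functor $\rho_{2n}\mapsto K_n$ into Hilbert spaces, and linear maps $h_i:P_n\to K_n$, $0\le i\le2n$, with $h_0=0$. They are subject to the following conditions.

a) If $S=S'\otimes S''\in(\rho_{2n},\rho_{2n'})$ with $S'\in(\rho_i,\rho_{i'})$, then $Sh_i=h_{i'}S$.

b) For $a,b\in P_n$,
$$2\langle (h_i-h_j)a,(h_k-h_l)b\rangle=\langle a,(C_{il}+C_{jk}-C_{ik}-C_{jl})b\rangle .$$

c) $\operatorname{Tr}(Cf_r)=c_rd_r$ for $r\ge0$, whether the word carrying $f_r$ begins with $\rho$ or with $\bar\rho$.

In particular $c(\iota)=0$ and $h_{2n}=0$. An element of $P_n$ pairs a copy of $\sigma$ in one arc of legs only with copies of $\bar\sigma$ in the cyclically complementary arc. So on $P_n$ we may compute $C_{ij}$ from either arc, and we read gaps modulo $2n$.

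The motivating example is the following.

**Lemma 2.2.** *Suppose that $\rho$ is a Hilbert space $H$, that $\bar\rho=\bar H$, that the arrows are linear maps, and that $R=\sum_i\bar\psi_i\otimes\psi_i$ for an orthonormal basis. Let $\xi\neq0$ be a traceless selfadjoint operator on $H$. If the action of $e^{is\xi}$, $s\in\mathbb R$, on the $\rho_{ij}$ commutes with all arrows, then $\rho$ has a potential.*

*Proof.* Here $d=\dim H$ and $\operatorname{Tr}$ is the operator trace. Scale $\xi$ so that $\operatorname{Tr}\xi^2=d$. Let $\xi_\sigma$ generate the action on $\sigma$ and put $c(\sigma)=\operatorname{Tr}(\xi_\sigma^2)/d(\sigma)$. Take $K_n=(H\otimes\bar H)^{\otimes n}$ and let $h_i$ be $\xi_{\rho_i}$ acting on the first $i$ legs. Then a) is clear.

For $i\le j$ we have $\langle a,(h_j-h_i)^2b\rangle=\operatorname{Tr}(\xi_{\rho_{ij}}^2X)$, where the arrow $X$ is a partial trace of $ba^*$. On an isotypic component, $\xi_{\rho_{ij}}$ acts on the irreducible factor and $X$ on the multiplicity space. We may therefore replace $\xi_{\rho_{ij}}^2$ by $C$. Since the $h_i$ are commuting selfadjoint operators on $K_n$, b) follows by polarization.

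Finally, the trace of $e^{is\xi}$ on $H$ or $\bar H$ is $d-ds^2/2+O(s^3)$. By the fusion rules, its trace on the range of $f_r$ is $U_r(d-ds^2/2)+O(s^3)$. This gives c). $\square$

We shall need some numerical information and one consequence of the axioms.

**Lemma 2.3.** *The sequence $c_r$ is convex, $c_1=1$, $c_2=2+2\kappa$, and $\gamma\ge2\kappa+8\kappa^2$.*

*Proof.* If $d=2\cosh\theta$ with $\theta>0$, then
$$c_r=\coth\theta\,\big((r+1)\coth((r+1)\theta)-\coth\theta\big),$$
and $x\coth x$ is convex. The case $d=2$ follows by continuity. From $U_2=t^2-1$ and $U_4=t^4-3t^2+1$ we get the value of $c_2$ and
$$\gamma=\frac{2\kappa(1+\kappa)(1+2\kappa)}{1-\kappa-\kappa^2}\ge2\kappa(1+4\kappa).\qquad\square$$

**Lemma 2.4.** *If $a\in P_n$, $0<i<2n$ and $e_ia=0$, then $\|e_ih_ia\|^2=\kappa\|a\|^2$.*

*Proof.* By (2.1), a) and b),
$$d\,\|e_ih_ia\|^2=\langle h_iR_{i+1}a,\,h_{i+2}R_{i-1}a\rangle
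=\tfrac12\langle R_{i+1}a,(C_{0i}+C_{0,i+2}-C_{i,i+2})R_{i-1}a\rangle .$$
Now $R_{i+1}^*$ commutes with $C_{0i}$, and $C_{0,i+2}R_{i-1}=R_{i-1}C_{0i}$. So the first two terms vanish by (2.1) and $e_ia=0$. As $C_{i,i+2}=c_2(1-e_{i+1})$ when $f_2$ is minimal, the third term is then $c_2\|a\|^2/2d=d\kappa\|a\|^2$. $\square$

Lemma 2.4 is thus asserted, and will be used, only under the hypothesis $M_2=TL_2$, which is in force throughout the next two sections.

## 3. The First New Intertwiners

In this section and the next we suppose that $\rho$ has a potential, that $M_n=TL_n$ for $n<m$, and that $M_m\ne TL_m$, where $m\ge4$. Our aim is a contradiction.

Write $f=f_m$, $\mathcal A=fM_mf$ and $\tau=\operatorname{Tr}/d_m$. We divide the scalar products of $P_m$ and $K_m$ by $d_m$, so that $\|f\|=1$. All norms below are Hilbert space norms.

Let $L$ be the orthogonal complement of $TL_m$ in $M_m$, and let $\ell=\dim L\ge1$. Capping two cyclically adjacent legs of $T\in L$ gives an element which is both Temperley–Lieb and orthogonal to all Temperley–Lieb diagrams. It is therefore zero. Hence
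$$\mathcal A=\mathbb Cf\oplus L .$$
The rotation $\mathcal F$ moving gap 2 to gap 0 is a unitary of $P_m$ preserving $TL_m$ and $L$.

Put $D=c_mf-Cf$. This is a selfadjoint central element of $\mathcal A$, and $\tau(D)=0$ by c). Regarding $D$ also as an operator of left multiplication, we set
$$D_\pm=\mathcal F^{\mp1}D\mathcal F^{\pm1},\qquad D'=\tfrac12(D_++D_-).$$

**Lemma 3.1.**a) *Let $T\in L$. If gaps $i$ and $j$ are at cyclic distance $r<m$, then $C_{ij}T=c_rT$. Furthermore,*
$$C_{0m}T=(c_m-D)T,\qquad C_{\pm2,\,m\pm2}T=(c_m-D_\pm)T .$$

b) *$K_m$ is a Hilbert $M_m$-bimodule. The vectors $x_j=h_j(1)$, $0\le j\le m$, satisfy*
$$h_ja=x_ja,\qquad h_{-j}a=ax_j,\qquad a\in M_m,$$
*and $x_j$ commutes with every element $b'\otimes b''$ of $M_m$ with $b'\in M_j$.*

*Proof.* a) Since all caps kill $T$, it is fixed by the Jones–Wenzl projection on any arc. For $r<m$ this projection is minimal, whichever letter the arc begins with, since rotation identifies the two spaces of arrows. So $C$ acts on it as $c_r$. For the arcs of length $m$, use the definition of $D$.

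b) The bimodule structure comes from the actions on the first and last $m$ legs. The vector $1\in P_m$ consists of nested cups, so $C_{j,-j}1=0$, and $h_j(1)=h_{-j}(1)$ by 2.1b). The remaining assertions follow from 2.1a). $\square$

We next bound $D$.

**Lemma 3.2.** $\|D\|^2<4\kappa$.

*Proof.* Let $g=f_{m-1}\otimes1$ and $g'=1\otimes f_{m-2}\otimes1$ in $M_m$. Wenzl's recursion reads
$$g=g'-\frac{d\,d_{m-3}}{d_{m-2}}\,g'e_1g' .$$
Since $g'$ commutes with $x_1$ and $g'g=g$, Lemma 2.4 gives
$$\|gx_1g\|^2=\tau(g)\Big(1-\frac{d\,d_{m-3}}{d_2\,d_{m-2}}\Big)
=\frac{d\,d_{m-1}}{d_m}\cdot\frac{d_m}{d_2\,d_{m-2}}<1 .$$
The last inequality holds because $d_{r+1}/d_r$ is strictly decreasing.

Let $T\in L$ be a unit vector and put $\eta=(h_m-h_{m-1})T$. By Lemma 3.1b), $g\eta g=\eta$. Hence
$$\langle gx_1g,\eta\rangle=\langle x_1,\eta\rangle
=\tfrac12\langle1,(C_{0m}+C_{1,m-1}-C_{1m}-C_{0,m-1})T\rangle=-\tfrac12\tau(DT).$$

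The projection $e_m$ on legs $m,m+1$ fixes $1\in P_m$. It commutes with $h_1$ and with both multiplications by $g$, so it fixes $gx_1g$. Also $e_m\eta=e_mh_mT$ has norm $\sqrt\kappa$ by Lemma 2.4. Thus $|\tau(DT)|<2\sqrt\kappa$, and the result follows since $D\in L$. $\square$

**Lemma 3.3.** *If $T\in L$ is a unit vector, then $|\langle f,D'T\rangle|\le2\kappa^2$.*

*Proof.* Let $\epsilon$ be the coefficient of the identity diagram in $\mathcal F^{\pm1}f$. The other diagrams are orthogonal to $\mathcal A$, so
$$|\langle f,D_\pm T\rangle|=|\langle\mathcal F^{\pm1}f,D\mathcal F^{\pm1}T\rangle|\le|\epsilon|\,\|D\| .$$

We recall how this well-known coefficient is computed. Write $d=q+q^{-1}$ and represent diagrams on tensor powers of $\mathbb C^2$, the cup being $q^{1/2}v_+\otimes v_-+q^{-1/2}v_-\otimes v_+$. Every diagram other than the identity kills $v_+^{\otimes m}$. Evaluating $\mathcal F^{\pm1}f$ on this vector shows that $\epsilon$ is the matrix element of $f$ between $v_+^{\otimes(m-2)}\otimes v_-^{\otimes2}$ and $v_-^{\otimes2}\otimes v_+^{\otimes(m-2)}$.

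On the words $w$ with two minus signs, $f$ projects onto the line through $\sum_w(-q)^{\operatorname{inv}w}w$, where $\operatorname{inv}w$ counts the pairs in which a minus precedes a plus. Therefore
$$\epsilon=\frac{q^{2(m-2)}}{\sum_wq^{2\operatorname{inv}w}}=\frac d{d_{m-1}d_{m-2}}\le\frac d{d_3d_2}=\frac{\kappa^2}{1-\kappa}.$$
Now use Lemma 3.2 and $\kappa\le\frac13$. $\square$

Put $y=x_m-x_{m-2}$ and $\Gamma=c_m-c_{m-2}$. By convexity,
$$\Gamma\ge c_2+\gamma. \tag{3.1}$$
Let $\delta=1$ if $m=4$, and $\delta=0$ otherwise.

If $Y$ is a real linear combination of the $x_j$, then by 2.1b) there is a real linear combination $Q_Y$ of the $C_{ij}$ with
$$\langle Ya,bY\rangle=\langle a,Q_Yb\rangle,\qquad a,b\in M_m .$$
In particular $Q_Y$ is selfadjoint. Two choices of $Y$ will be needed.

**Lemma 3.4.** *Let $T\in L$ and $\alpha\ge0$.*

a) *For $Y=x_2-y$ we have $\langle f,Q_Yf\rangle\le2c_2$ and*
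$$Q_YT=\big(-\gamma-2\Gamma+D+(1+\delta)D'\big)T .$$

b) *For $Y=x_1-\alpha y$ we have $\langle f,Q_Yf\rangle\le1+\alpha^2c_2$ and*
$$Q_YT=\big(-\kappa-\alpha(\Gamma-D)+\tfrac12\alpha^2(\delta D'-\gamma)\big)T .$$

*Proof.* We have $ya=(h_m-h_{m-2})a$ and $Ty=(h_m-h_{m+2})T$. By 2.1b), twice each scalar product in the first column below is $\langle a,XT\rangle$, with $X$ as in the second column. The third column follows from Lemma 3.1a).

| | $X$ | $X$ on $L$ |
|---|---|---|
| $\langle x_1a,Tx_1\rangle$ | $C_{01}+C_{0,-1}-C_{1,-1}$ | $-2\kappa$ |
| $\langle x_2a,Tx_2\rangle$ | $C_{02}+C_{0,-2}-C_{2,-2}$ | $\delta D'-\gamma$ |
| $\langle ya,Ty\rangle$ | $C_{m,m+2}+C_{m-2,m}-C_{m-2,m+2}$ | $\delta D'-\gamma$ |
| $\langle x_2a,Ty\rangle$ | $C_{2,m+2}+C_{0m}-C_{2m}-C_{0,m+2}$ | $2\Gamma-D-D_+$ |
| $\langle ya,Tx_2\rangle$ | $C_{0m}+C_{m-2,-2}-C_{m,-2}-C_{0,m-2}$ | $2\Gamma-D-D_-$ |
| $\langle x_1a,Ty\rangle$ | $C_{1,m+2}+C_{0m}-C_{1m}-C_{0,m+2}$ | $\Gamma-D$ |
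| $\langle ya,Tx_1\rangle$ | $C_{0m}+C_{m-2,-1}-C_{m,-1}-C_{0,m-2}$ | $\Gamma-D$ |

In the second and third rows, note that for $m=4$ the two gaps at distance 4 are opposite, and $D_+=D_-$ on $L$. The formulae for $Q_YT$ follow.

Next, $\langle f,Q_Yf\rangle=\|fYf\|^2\le\|Yf\|^2$. We have $\|x_1f\|^2=1$ and $\|x_2f\|^2=\|yf\|^2=c_2$. For $j=1,2$, convexity gives
$$2\langle x_jf,yf\rangle=c_m-c_{m-2}-c_{m-j}+c_{m-j-2}\ge0 .$$
This proves both bounds. $\square$

## 4. Supertransitive Objects

We now use positivity in two forms. If $p\in\mathcal A$ is a projection, then
$$\langle p,Q_Yp\rangle=\|pYp\|^2\ge0. \tag{4.1}$$
If $a$ runs over an orthonormal basis of $\mathcal A$, then
$$\sum_a\langle a,Q_Ya\rangle\ge0. \tag{4.2}$$
Indeed, the sum is independent of the basis, and the matrix units $u_{st}$ of a simple summand of $\mathcal A$ satisfy
$$\sum_{s,t}\langle Yu_{st},u_{st}Y\rangle=\Big\|\sum_tu_{1t}Yu_{t1}\Big\|^2 .$$

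Let $s$ be the ordinary trace of the operator $D$ on the vector space $\mathcal A$. As $\langle f,Df\rangle=0$, it is also the trace of the compression to $L$ of $D$, and hence of $D'$. So (4.2), Lemma 3.4a) and (3.1) give
$$(2+\delta)s\ge2c_2(\ell-1)+3\ell\gamma>0. \tag{4.3}$$

In particular $D\ne0$. Let $z>0$ be its largest eigenvalue and $p\in\mathcal A$ the corresponding spectral projection. Since $\tau(D)=0$, we have $p\ne f$. Put
$$\mu=\frac{\tau(p)}{1-\tau(p)} .$$
Then $p$ is a positive multiple of $\sqrt\mu\,f+T$, where
$$T=\mu^{-1/2}p-\mu^{1/2}(f-p)$$
is a unit vector of $L$. From $\tau(D)=0$ we find
$$\langle f,DT\rangle=\sqrt\mu\,z,\qquad\langle T,DT\rangle=(1-\mu)z. \tag{4.4}$$
Lemma 3.2 now yields
$$\mu z^2<4\kappa. \tag{4.5}$$

We shall obtain incompatible bounds for $\mu$.

**Lemma 4.1.** *If $\ell\ge2$, then $\mu<3/10$.*

*Proof.* The mean of $D$ on $f-p$ is $-\mu z$. So one of the $\ell+1$ eigenvalues of $D$ on $\mathcal A$ is at most $-\mu z$, and $s\le(\ell-\mu)z$. By (4.3),
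$$z\ge\tfrac23c_2\Big(1-\frac1\ell\Big)+\gamma+\frac{\mu z}\ell .$$
In particular $z\ge c_2/3+\gamma\ge4\kappa$, so $\mu z<1<\frac23c_2$ by (4.5). The right-hand side therefore increases with $\ell$, and we may replace $\ell$ by 2:
$$(2-\mu)z\ge\tfrac23c_2+2\gamma\ge\tfrac43(1+4\kappa+12\kappa^2)\ge\tfrac43\big(\tfrac{13}{16}+7\kappa\big).$$
The last step is the inequality $12(\kappa-\frac18)^2\ge0$.

Squaring and using $(a+b)^2\ge4ab$, we get
$$(2-\mu)^2z^2>40\kappa>10\mu z^2 .$$
Since $\mu<2$, this forces $\mu<3/10$. $\square$

**Lemma 4.2.** *If $\ell=1$, then $\mu<3/10$.*

*Proof.* Put $u=1-\mu$. Now $T$ is an eigenvector of $\mathcal F$, so $\langle T,D_\pm T\rangle=uz$. Consider the vector $\eta=x_2T-Ty$. By the fourth row of the table and (3.1),
$$\|\eta\|^2=2c_2-2\Gamma+2uz\le2uz-2\gamma .$$
On the other hand, Lemma 2.4 gives
$$\|\eta\|^2\ge\|(1-f)x_2T\|^2+\|Ty(1-f)\|^2\ge\|e_2h_2T\|^2+\|e_{m+2}h_{m+2}T\|^2=2\kappa .$$
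Hence $uz\ge\gamma+\kappa\ge3\kappa$, and in particular $0<u<1$.

Apply (4.1) with $Y=x_2-y$. By Lemmas 3.3 and 3.4a) and by (4.4),
$$0\le2c_2\mu+2\mu z+8\kappa^2-\gamma-2\Gamma+3uz .$$
Using (3.1) and Lemma 2.3, this becomes
$$(2+u)z\ge2c_2u+3\gamma-8\kappa^2\ge4u+(6+4u)\kappa. \tag{4.6}$$

Multiplying by $z$ and using (4.5), we find
$$(2+u)z^2\ge4uz\ge12\kappa>3(1-u)z^2,$$
so $u>1/4$. Squaring (4.6) instead gives
$$(2+u)^2z^2\ge16u(6+4u)\kappa>8u(3+2u)(1-u)z^2 ,$$
that is,
$$-16u^3-9u^2+20u-4<0 .$$
This polynomial is concave for $u>0$. It takes the positive values $0.1875$ at $u=1/4$ and $0.102$ at $u=7/10$. Hence $u>7/10$. $\square$

**Theorem 4.3.** *Let $\rho$ be an irreducible object with $d(\rho)\ge2$ and $M_3=TL_3$. If $\rho$ has a potential, then $M_n=TL_n$ for all $n$.*

*Proof.* Taking partial traces shows that $M_n=TL_n$ for $n\le3$. If the theorem fails, we are therefore in the situation of Section 3, and $\mu<3/10$ by Lemmas 4.1 and 4.2.

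Apply (4.1) with $Y=x_1-\alpha y$. Since $\langle T,D'T\rangle\le z$, Lemmas 3.3 and 3.4b) and (4.4) give
$$0\le\mu(1+\alpha^2c_2)+2\alpha\mu z+2\alpha^2\kappa^2-\kappa-\alpha\Gamma+\alpha(1-\mu)z+\tfrac12\alpha^2(z-\gamma).$$
Now $2\mu\kappa+2\kappa^2\le\gamma/2$ and $\Gamma\ge2+4\kappa+8\kappa^2$. Hence, for all $\alpha\ge0$,
$$0\le\mu(1+2\alpha^2)-\kappa-\alpha(2+4\kappa+8\kappa^2)+\alpha(1+\mu)z+\tfrac12\alpha^2z .$$

Taking $\alpha=0$ gives $\mu\ge\kappa$, so $z<2$ by (4.5). We may therefore take $\alpha=1-z/2\in(0,1)$, and obtain
$$\kappa(1+4\alpha)+8\alpha\kappa^2\le\mu(1+2\alpha)-\alpha^2(1+\alpha).$$
By (4.5), $\kappa>\mu(1-\alpha)^2$. Since $(1-\alpha)^2(1+4\alpha)=1+2\alpha-7\alpha^2+4\alpha^3$, it follows that
$$8\mu^2(1-\alpha)^4<\alpha\big(\mu(7-4\alpha)-1-\alpha\big).$$

With $r=1/\mu>10/3$, this reads
$$8(1-\alpha)^4<\alpha\big(r(7-r)-\alpha r(4+r)\big)\le\alpha(12.25-24.4\,\alpha).$$
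The left-hand side lies above its tangent at $\alpha=0.4$, which is $3.8016-6.912\,\alpha$. So
$$24.4\,\alpha^2-19.162\,\alpha+3.8016<0 .$$
This is impossible, because $19.162^2<368<4\cdot24.4\cdot3.8016$. $\square$

## 5. Intermediate Quantum Groups

A quantum subgroup $G\subset O_N^+$ is a compact matrix quantum group whose fundamental representation $u$ on $\mathbb C^N$ is unitary with selfadjoint entries. As usual, we identify quantum groups with the same Hopf $^*$-algebra.

By Woronowicz's duality [22], $G$ is determined by the spaces $(u^r,u^s)$ of intertwiners between tensor powers, and inclusions of quantum groups correspond to reverse inclusions of these spaces. They are spanned by the noncrossing pairings for $O_N^+$ [1], and by all pairings for $O_N$. We have $G\subset O_N$ exactly when the flip lies in $(u^2,u^2)$. We have $G\subset O_N^*$ exactly when the transposition $w$ of the first and third factors lies in $(u^3,u^3)$ [6].

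We take $\rho=\bar\rho=u$, so that $M_n=(u^n,u^n)$.

**Theorem 5.1.** *Let $N\ge2$ and $G\subset O_N^+$. If $\dim(u^3,u^3)=5$ and the group of classical points of $G$ is infinite, then $G=O_N^+$.*

*Proof.* We have $M_3=TL_3$, so $u$ is irreducible and $d(u)=N$. The classical points form an infinite closed subgroup of $O_N$, which contains a nontrivial one-parameter group. Its generator is antisymmetric, hence traceless. By Lemma 2.2 and Theorem 4.3, $M_n=TL_n$ for all $n$.

The ranges of the $f_n$ are thus irreducible, and have dimension greater than 1 for $n\ge1$. So odd powers of $u$ have no invariant vectors. By Frobenius reciprocity, every space $(u^r,u^s)$ is that of $O_N^+$. $\square$

It remains to examine six points.

**Lemma 5.2.** *Let $N\ge3$ and $O_N\subset G\subset O_N^+$. If $M_2=TL_2$ and $M_3\ne TL_3$, then $w\in M_3$.*

*Proof.* Number the six legs cyclically. The fifteen pairings are linearly independent for $N\ge3$. Those with crossings are $w$ and
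$$A_i=A_{i+3}=\{i,i+3\}\{i+1,i+5\}\{i+2,i+4\},$$
$$B_i=\{i,i+1\}\{i+2,i+4\}\{i+3,i+5\}.$$
Write $S\in M_3$, modulo $TL_3$, as
$$S=tw+\sum_{i=1}^3a_iA_i+\sum_{i=1}^6b_iB_i .$$
Capping legs $j,j+1$ must leave no crossing, so
$$Nb_j+b_{j-1}+b_{j+1}+a_j+a_{j+1}=0. \tag{5.1}$$
As $N\ge3$, these equations determine the $b_j$ from the $a_j$, and $b_{j+3}=b_j$. Thus $\Lambda=M_3/TL_3$ is a nonzero space of vectors $(t,a_1,a_2,a_3)$. Rotation by one leg shows that $\Lambda$ is invariant under cyclic permutation of the $a_i$. We must show that $(1,0,0,0)\in\Lambda$.

Let $\pi$ be the homomorphism from the Brauer algebra onto the group algebra of $S_3$ which kills the pairings that are not permutations. Let $s_1,s_2$ be the adjacent transpositions and $g$ the 3-cycle $A_3$. Up to an additive scalar,
$$\pi(S)=tw+b_3(s_1+s_2)+a_1g^{-1}+a_3g. \tag{5.2}$$
In particular, $s_1$ and $s_2$ have equal coefficients in every element of the algebra $\pi(M_3)$. Moreover, $\pi(S)$ has at most $1+\dim\Lambda$ distinct eigenvalues.

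Suppose first that $\Lambda$ contains $S_\omega=(0,\bar\omega,1,\omega)$ for a primitive cube root of unity $\omega$. By (5.1), $b:=b_3=1/(N-1)$. The eigenvalues of (5.2) in the irreducible representations of $S_3$ are
$$-1-2b\;<\;\tfrac12-\sqrt{\tfrac94+b^2}\;<\;-1+2b\;<\;\tfrac12+\sqrt{\tfrac94+b^2},$$
so $\dim\Lambda\ge3$.

If $\Lambda$ also contained $S_{\bar\omega}$, then $\pi(M_3)$ would contain $g-g^{-1}$. Its commutator with $\pi(S_\omega)$ is $\pm2b(s_1-s_2)$, which cannot lie in $\pi(M_3)$. Hence $\Lambda$ contains the whole plane $a_1=a_2=a_3$, and we are done.

Otherwise $\Lambda$ lies in that plane, and we may suppose it is spanned by a single vector $(t,a,a,a)$. Then $b:=b_3=-2a/(N+2)$. With $t'=t-b$, the eigenvalues of (5.2) are
$$2a\pm(3b+t'),\qquad -a\pm t',$$
and at most two of them are distinct. If $a\ne0$, the two pairs have different midpoints. One pair must then collapse to a point belonging to the other. Either possibility gives $a=\pm b$, whereas $|b|<|a|$. So $a=0$. $\square$

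**Theorem 5.3.** *Let $N\ge2$. If $O_N\subset G\subset O_N^+$, then $G$ is $O_N$, $O_N^*$ or $O_N^+$.*

*Proof.* If $M_2\ne TL_2$, then $M_2$ contains the flip and $G=O_N$. If $M_3=TL_3$, then $G=O_N^+$ by Theorem 5.1.

In the remaining case $w\in M_3$. This is Lemma 5.2 for $N\ge3$, and for $N=2$ it holds because $O_2^*=O_2^+$. Thus $O_N\subset G\subset O_N^*$, and by [5] no quantum group lies strictly between these two. $\square$

It follows that $O_N$ and any quantum subgroup not contained in $O_N^*$ together generate $O_N^+$. The case of $O_{N-1}^+$, $N\ge4$, was treated in [8].

We next consider the quantum automorphism group $\operatorname{Aut}^+(B(H))$ of a full matrix algebra with its trace. Its classical points form the projective unitary group $PU_N$.

**Theorem 5.4.** *Let $\dim H=N\ge2$. There is no quantum group strictly between $PU_N$ and $\operatorname{Aut}^+(B(H))$.*

*Proof.* Let $G$ be an intermediate quantum group. Its invariant vectors in $B(H)^{\otimes n}=(H\otimes\bar H)^{\otimes n}$ form a planar algebra [3]. By bending legs they give a 2-$C^*$-category of the kind in Lemma 2.2, with $\rho=H$. Since $G\supset PU_N$, the object $\rho$ has a potential and $\dim M_3\le6$.

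If $\dim M_3=5$, then all invariant vectors are Temperley–Lieb by Theorem 4.3. Thus $G=\operatorname{Aut}^+(B(H))$ by [2].

If $\dim M_3=6$, the transposition $w$ of the outer factors of $H\otimes\bar H\otimes H$ is an arrow. So is its rotation $w'$, the analogous transposition on $\bar H\otimes H\otimes\bar H$. The product $(w\otimes1)(1\otimes w')$ is the flip of $B(H)\otimes B(H)$. Hence $G$ is classical and equals $PU_N$. $\square$

## 6. Subfactors and Property (T)

We return to the general setting. Let $\mathcal T$ be the tensor $C^*$-category generated by $\rho\bar\rho$, and let $C^*(\mathcal T)$ be the universal $C^*$-completion of its fusion algebra defined by Popa and Vaes [17]. In this algebra $\|[\sigma]\|=d(\sigma)$, and the dimension is a character. We use two results.

First, $\mathcal T$ has property (T) if and only if $C^*(\mathcal T)$ contains a nonzero projection $p$ with $[\sigma]p=d(\sigma)p$ for all $\sigma$ [17].

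Secondly, by Neshveyev and Yamashita [16], every state $\omega$ of $C^*(\mathcal T)$ comes from a possibly infinite direct sum $\zeta$ of objects, a unitary half-braiding $\varepsilon(\sigma)\in(\sigma\zeta,\zeta\sigma)$ and an isometry $v\in(\iota,\zeta)$. This means that, for irreducible $\sigma$,
$$(v^*\otimes1_\sigma)\circ\varepsilon(\sigma)\circ(1_\sigma\otimes v)=\frac{\omega(\sigma)}{d(\sigma)}\,1_\sigma . \tag{6.1}$$
Conversely, all such data define a state.

**Lemma 6.1.** *If $M_2=TL_2$ and $\mathcal T$ does not have property (T), then $\rho$ has a potential.*

*Proof.* Suppose that $d^2$ were isolated in the spectrum of $[\rho\bar\rho]$, with spectral projection $p$. The element $[\rho\bar\rho]^n/d^{2n}$ fixes $p$ and is a convex combination of the contractions $[\sigma]/d(\sigma)$. Strict convexity of Hilbert space then gives $[\sigma]p=d(\sigma)p$ for all $\sigma$, which is property (T).

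There is therefore a sequence of numbers $0<t<d$ tending to $d$, and for each of them a state $\omega$ with $\omega((\rho\bar\rho)^n)=t^{2n}$ for all $n$. The conjugate half-braiding on $\bar\zeta$ yields the state $\sigma\mapsto\omega(\bar\sigma)=\overline{\omega(\sigma)}$. By averaging, we may suppose that $\omega$ is real on objects.

Extend $\omega$ to the subobjects of all the $\rho_{ij}$ by setting $\omega(\sigma)$ equal to
$$t^{-1}\omega(\sigma\bar\rho),\qquad t^{-1}\omega(\rho\sigma),\qquad t^{-2}\omega(\rho\sigma\bar\rho),$$
according as $j$ alone, $i$ alone, or both are odd. The extension is additive and invariant under conjugation, and $\omega(\rho_{ij})=t^{j-i}$. Its value on the range of $f_r$ is therefore $U_r(t)$. Let $\Phi$ be the central element with values $\varphi(\sigma)=\omega(\sigma)/d(\sigma)$.

Put $K_n=(\iota,\zeta\rho_{2n})$ and define $v_i:P_n\to K_n$ by
$$v_ia=(\varepsilon(\rho_i)\otimes1)\circ(1_{\rho_i}\otimes v\otimes1)\circ a\quad(i\text{ even}),\qquad
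v_i=t^{-1}R_i^*v_{i+1}R_i\quad(i\text{ odd}).$$
These maps satisfy 2.1a): for even $i$ by naturality, and hence also for odd $i$. We claim that
$$\langle v_ia,v_jb\rangle=\langle a,\Phi_{ij}b\rangle. \tag{6.2}$$

For even $i$ and $j$ this is (6.1). For an odd index, move the corresponding $R^*$ to the other side of the scalar product and commute it past $v$ using 2.1a). The even case then gives $\Phi$ on an interval one leg longer, with $t^{-1}$ times the partial trace taken over that leg. This is exactly the extension of $\varphi$ just defined.

In particular the $v_i$ are isometries, so $|\varphi|\le1$. Now set
$$h_i=\frac{v_i-v_0}{\sqrt{2(1-t/d)}},\qquad c(\sigma)=\frac{1-\varphi(\sigma)}{1-t/d}\ge0 .$$
Then 2.1a) holds, and 2.1b) follows from (6.2). As $t\to d$,
$$\frac{\operatorname{Tr}(Cf_r)}{d_r}=\frac{1-U_r(t)/U_r(d)}{1-t/d}\longrightarrow c_r .$$

Every irreducible $\sigma$ lies under some $f_r$. Since $c\ge0$, each $c(\sigma)$ remains bounded, and so does each $h_i$, because $\|h_ia\|^2=\langle a,C_{0i}a\rangle$. An ultraproduct along the sequence is the required potential. $\square$

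**Theorem 6.2.** *Let $\mathcal N\subset\mathcal M$ be a finite index inclusion of $II_1$-factors, with Jones tower $\mathcal N\subset\mathcal M\subset\mathcal M_1\subset\mathcal M_2\subset\cdots$. Suppose that it is 3-supertransitive, that is, $\mathcal N'\cap\mathcal M_2$ is generated by the Jones projections. Then its standard invariant is either Temperley–Lieb or has property (T).*

*Proof.* Below index 4 the depth is finite and property (T) is automatic. Otherwise take for $\rho$ the $\mathcal N$–$\mathcal M$ bimodule $L^2(\mathcal M)$, and combine Lemma 6.1 with Theorem 4.3. $\square$

**Corollary 6.3.** *A 3-supertransitive subfactor of index greater than 4 with amenable standard invariant has finite depth.*

*Proof.* The Temperley–Lieb invariant is not amenable at such an index, so property (T) holds. Amenability and property (T) together imply finite depth [17]. $\square$

The number 3 cannot be lowered in Theorems 4.3 and 6.2 or in Corollary 6.3. For $N\ge3$, the defining representation of $SU(N)$ has $M_2=TL_2$ and $\dim M_3=6$. It has a potential, and its standard invariant is amenable and of infinite depth.
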